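# A convex projective Dehn filling theorem in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a one-cusped hyperbolic 4-manifold of finite volume all of whose Dehn fillings, with at most seven exceptions, admit properly convex real projective structures. This answers a question of Choi, Lee and Marquis. In dimensions 5 and 6 we find hyperbolic manifolds with infinitely many properly convex Dehn fillings that are closed manifolds, not only orbifolds. We also obtain closed orbifold fillings in dimension 7, and fillings of finite volume in dimensions 8 and 9.

## 1. Introduction

### 1.1. Motivation

Let $M$ be a compact $d$-manifold bounded by tori, whose interior is hyperbolic of finite volume. A *slope* on a boundary torus is a primitive class in its first homology, up to sign. Dehn filling attaches $\mathbb D^2\times\mathbb T^{d-2}$ so that the slope bounds the disc. Using a non-primitive class instead gives an orbifold.

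For $d=3$, Thurston [Th] proved that the fillings are hyperbolic once finitely many slopes on each torus are excluded. For $d\ge4$ this fails, and one looks for a more flexible geometry. An orbifold is *properly convex* if it is the quotient of a properly convex domain of the projective sphere $\mathbb S^d$ by a discrete subgroup of $\mathrm{SL}^\pm_{d+1}(\mathbb R)$.

**Question** (Choi–Lee–Marquis [CLM, Question 1.1]). Does there exist such an $M$, with $d\ge4$, whose Dehn fillings are all properly convex once finitely many slopes on each boundary torus are excluded?

### 1.2. Earlier work and results

As evidence for a positive answer, the main theorem of [CLM] gives hyperbolic Coxeter orbifolds with infinitely many properly convex fillings. These are closed for $d=4,5,6$ and of finite volume for $d=7$. The direction of the filling curve is fixed and only its multiplicity varies. On a fixed manifold cover, almost all of these fillings are therefore singular.

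Lee, Marquis and Riolo [LMR] later found a hyperbolic 4-manifold for which every multiplicity works, so that one of the fillings is a manifold. Weisman [W] proved a general stability theorem for representations undergoing Dehn filling, which takes the existence of the representations as a hypothesis. To our knowledge, no hyperbolic manifold of dimension at least 4 was known to have infinitely many properly convex manifold fillings.

We answer the question affirmatively.

**Theorem A.** *There is a compact 4-manifold $M$, bounded by a single 3-torus and with interior hyperbolic of finite volume, such that all but at most seven Dehn fillings of $M$ are properly convex. There are infinitely many such $M$.*

We say that a sequence of properly convex fillings *converges* if the holonomies converge to the hyperbolic holonomy and the closures of the domains converge to $\overline{\mathbb H^d}$ in the Hausdorff topology.

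**Theorem B.** *For $d=4,5,6$, some finite volume hyperbolic $d$-manifold with torus cusps has a convergent sequence of properly convex Dehn fillings that are closed manifolds, with the lengths of the slopes tending to infinity.*

**Theorem C.** *For $d=7,8,9$, some finite volume hyperbolic $d$-orbifold has a convergent sequence of properly convex fillings of one cusp, along curves whose lengths tend to infinity. The fillings are closed for $d=7$ and have finite Busemann volume for $d=8,9$.*

The manifolds of Theorem A are non-orientable. We do not know whether its conclusion can hold for an orientable manifold, or in dimension at least 5.

### 1.3. Strategy to find the examples

We take a lattice $L$ in the boundary of the upper half-space and reflect in the hemispheres of radius $\sqrt2$ centered on $L$. This is Conway's construction for the Leech lattice [Co]; see [BM, Proposition 4.5] for other lattices. We retain the translations by $L$ as generators. In dimension 4 the cusp then has no mirrors, so no filling direction is imposed. The orbifold has a manifold cover with one cusp. (The first one-cusped hyperbolic 4-manifolds are due to Kolpakov and Martelli [KM].)

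The Cartan matrix of Vinberg's theory [V1] becomes a single exponential sum on $L$, which in dimension 4 must satisfy ten equations. The implicit function theorem solves nine of them. We solve the tenth by showing that its defect changes sign, with an estimate that is uniform in the slope. Convexity comes from gluing convex hypersurfaces, following Koszul [K] and Cooper, Long and Tillmann [CLT].

### 1.4. Organization of the paper

Section 2 recalls a convexity criterion, and Section 3 constructs the hyperbolic examples. Section 4 reduces Dehn filling to finitely many equations. We solve them in Section 5 for $d=4$ and in Section 6 for $d\ge5$. Section 7 proves the theorems.

## 2. Preliminary

### 2.1. Hyperbolic space and reflections

Let $E$ be a Euclidean space of dimension $d-1$, with quadratic form $q_0=|\cdot|^2$. We identify $E$ with $E^*$. Give $V=\mathbb R\oplus E\oplus\mathbb R$ the Lorentzian form $|y|^2+2y_0^2-y_0y_\infty$. The map
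$$\iota(x,h)=h^{-1}(1,\;x,\;|x|^2+h^2+2)$$
identifies $\mathbb H^d=E\times\mathbb R_{>0}$ with the hyperboloid. An isometry $\pi$ of $E$ acts on $V$ by the linear map sending $(1,x,|x|^2)$ to $(1,\pi x,|\pi x|^2)$. We write $\tau_x$ for the translation by $x$. Put
$$b=(1,0,0),\qquad \alpha_m(y_0,y,y_\infty)=2y_0+\langle m,y\rangle-\tfrac12y_\infty\quad(m\in E).$$
Then $\sigma=\mathrm{Id}-\alpha_0\otimes b$ is the reflection in the hemisphere $|x|^2+h^2=2$. Let $\sigma_x=\tau_x\sigma\tau_x^{-1}$.

Two reflections $\mathrm{Id}-\alpha\otimes b$ and $\mathrm{Id}-\alpha'\otimes b'$ commute if $\alpha(b')=\alpha'(b)=0$. Their product has order 3 if $\alpha(b')\alpha'(b)=1$.

### 2.2. A convexity criterion

Let $f$ be an immersion of a $d$-manifold in $V\smallsetminus\{0\}$, transverse to the rays. Locally it defines a function $r$ by $r(cf(p))=c$ for $c>0$. We call $f$ *convex* if $-\log r$ has positive definite Hessian. That Hessian then equals $(dr/r)^2+g_f$ for a Riemannian metric $g_f$ on the manifold.

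Convexity is an open, $\mathrm{GL}(V)$-invariant condition on the 2-jet of $f$. The map $\iota$ is convex, and $g_\iota$ is the hyperbolic metric.

**Theorem 2.1** (Shima–Yagi [SY], after Koszul [K]; see [CLT, Section 3]). *If a simply connected affine manifold carries a function whose Hessian is a complete Riemannian metric, then its developing map is a diffeomorphism onto a convex domain.*

**Corollary 2.2.** *Let $\mathcal Q$ be a connected $d$-orbifold with finitely generated fundamental group. Suppose it has an atlas of convex immersions whose transition maps and local groups come from $\mathrm{GL}(V)$, and that the resulting metric is complete. Then $\mathcal Q$ is properly convex.*

*Proof.* The holonomy is injective on local groups. By Selberg's lemma, $\mathcal Q$ therefore has a finite manifold cover $X$. By Theorem 2.1, $\widetilde X\times\mathbb R_{>0}$ develops diffeomorphically onto a convex cone. On this cone $r$ is positive and concave, so it is constant on any complete line. Since $-\log r$ is strictly convex, the cone contains no line. ∎

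## 3. The hyperbolic examples

### 3.1. The lattices

In each case $E=F^\perp\oplus F$, where $F^\perp=\{x\in\mathbb R^N:\sum x_j=0\}$. The group $\mathfrak S_N$ permutes these coordinates and fixes $F$.

**Dimension 4.** Take $N=1$, so that $E=F$. Let $L$ have a basis $v_1,v_2,v_3$ with
$$|v_i|^2=4,\qquad\langle v_i,v_j\rangle=-1\quad(i\ne j).$$
Write $v_{ij}=v_i+v_j$ and $v_{123}=v_1+v_2+v_3$. We have
$$\Big|\sum k_iv_i\Big|^2=2\sum k_i^2+\sum_{i<j}(k_i-k_j)^2.$$
So the nonzero vectors of squared length less than 8 are the $\pm v_i$, of squared length 4, and the $\pm v_{ij},\pm v_{123}$, of squared length 6.

**Dimensions 5 to 9.** Let $\varepsilon_1,\dots,\varepsilon_N$ be the standard basis of $\mathbb R^N$, and let $\omega_j$ be the projection of $\varepsilon_1+\dots+\varepsilon_j$ to $F^\perp$. Let $L$ be generated by the root lattice $A_{N-1}$ and the vectors $v_i=\omega_{j_i}+w_i$ of the table. For $d=5,6$, the space $F$ is a plane spanned by $w_1,w_2,w_3$ with $w_1+w_2+w_3=0$. For $d\ge7$ it is a line spanned by $w_1$.

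| $d$ | $N$ | $j_i$ | squared lengths of the $w_i$ | diagrams used in Lemma 3.2 |
|---|---|---|---|---|
| 5 | 3 | $1,1,1$ | $10/3,\ 10/3,\ 10/3$ | $A_1\times A_4$ |
| 6 | 4 | $1,1,2$ | $13/4,\ 13/4,\ 3$ | $A_1\times A_5,\ A_1\times D_5,\ E_6$ |
| 7 | 6 | $3$ | $5/2$ | $A_1\times E_6,\ D_7$ |
| 8 | 7 | $3$ | $16/7$ | $A_1\times E_7,\ D_8,\ E_8,\ \tilde D_7$ |
| 9 | 8 | $4$ | $2$ | $A_1\times\tilde E_7,\ \tilde D_8,\ \tilde E_8$ |

In each row $|v_i|^2=4$. Every nonzero vector of $\sum\mathbb Zw_i$ other than the $\pm w_i$ has squared length at least 8.

### 3.2. The orbifolds

Set
$$\Pi=L\rtimes\mathfrak S_N,\qquad \Gamma=\langle\Pi,\sigma\rangle,\qquad \mathcal O=\mathbb H^d/\Gamma .$$
Let $\mathcal A$ be the alcove with vertices $0,\omega_1,\dots,\omega_{N-1}$, a point if $d=4$. For $d\ge5$, let $r_0\in\Pi$ be the reflection in its wall $x_1-x_N=1$.

**Lemma 3.1.** *The group $\Gamma$ is discrete. It is obtained from $\Pi$ by adjoining an involution $\sigma$ that commutes with $\mathfrak S_N$, subject to the relations $(\sigma\sigma_{v_i})^2=1$ and*
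$$(\sigma\sigma_{v_{ij}})^3=(\sigma\sigma_{v_{123}})^3=1\quad(d=4),\qquad(\sigma r_0)^3=1\quad(d\ge5).$$

*Proof.* Let $P$ be the region above $\mathcal A\times F$ and outside the hemispheres of radius $\sqrt2$ centered at the points of $L\cap(\mathcal A\times F)$. There is one center over each point of the projection of $L$ to $F$, and its $F^\perp$-component is a vertex of $\mathcal A$.

Two hemispheres meet at angle $\pi/2$ or $\pi/3$ when the squared distance of their centers is 4 or 6. They are disjoint in $\mathbb H^d$ when it is at least 8. A hemisphere is orthogonal to the vertical walls through its center, and makes an angle $\pi/3$ with the remaining wall. Thus $P$ is a locally finite Coxeter polyhedron, and its reflection group $W$ has the corresponding Coxeter presentation [V2].

The stabilizer $\Pi_{\mathcal A}$ of $\mathcal A\times F$ in $\Pi$ permutes the centers simply transitively, and $\Gamma=W\rtimes\Pi_{\mathcal A}$. Every Coxeter relation involving a hemisphere is $\Pi$-conjugate to one of those listed. ∎

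The stabilizer of $\infty$ in $\Gamma$ is $\Pi$, and the horoball $\{h>\sqrt2\}$ is disjoint from its other translates.

**Lemma 3.2.** *The orbifold $\mathcal O$ has finite volume. For $d\le7$ it has one cusp. For $d=8,9$, each additional cusp group is a reflection group of type $\tilde D_7$, $\tilde D_8$, $\tilde E_8$ or $\tilde E_7\times\tilde A_1$.*

*Proof.* We determine the points of $E$ missed by the open balls of radius $\sqrt2$ centered on $L$.

Let $d=4$. The $L$-translates of the six simplices with vertices $0,v_i,v_{ij},v_{123}$ triangulate $E$. If $x=\sum\beta_kc_k$ is a convex combination of the vertices of one of them, then
$$\sum_k\beta_k|x-c_k|^2=2-\sum_{k,l}\beta_k\beta_l\big(2-\tfrac12|c_k-c_l|^2\big)<2,$$
because the matrix in parentheses is the Cartan matrix of $A_4$. So no point is missed.

Let $d\ge5$ and $x=x'+y\in\mathcal A\times F$. The space $F$ is tiled by triangles or segments with edge vectors $\pm w_i$. Write $y=\sum\beta_ky_k$ as a convex combination of the vertices of one tile, and let $c_k=c_k'+y_k$ be the centers over them. The function $\sum\beta_k|x-c_k|^2$ is strictly convex in $x'$. Since $|c_k-c_l|^2=4$ for $k\ne l$, its value at a vertex $x'=\omega$ of $\mathcal A$ is
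$$2-\Big(2\sum\beta_k^2-\Big|\sum\beta_k(c_k'-\omega)\Big|^2\Big).$$

Consider the Cartan matrix of these hemispheres and of the $N-1$ vertical walls through $\omega$. The vectors $c'_k-\omega$ are fundamental weights for these walls, or zero. Hence the form in parentheses is the Schur complement of the block $A_{N-1}$.

The diagram of this matrix is an $N$-cycle with one pendant node for each $c_k$, from which one node of the cycle is deleted. The table lists the possibilities. A spherical diagram gives no missed point. Each of the other diagrams gives at most one, and the walls of its affine component pass through that point.

So $P/\Pi_{\mathcal A}$ has finitely many facets and finitely many ideal points, and hence has finite volume. The group $\Pi_{\mathcal A}$ acts freely on $E$. Therefore each additional cusp group is an affine reflection group of rank $d-1$ containing one of the listed affine components. This determines its type. ∎

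The next lemma is needed only for $d=8,9$.

**Lemma 3.3.** *Let $W_c$ be an additional cusp group, and let $\rho:W_c\to\mathrm{GL}(V)$ be close to the inclusion. There is a $\rho$-equivariant immersion $\iota_c=k\circ\iota\circ A$. Here $k\in\mathrm{GL}(V)$, and $A$ stretches one horizontal direction in half-space coordinates with the cusp at infinity. Both $k$ and $A$ tend to the identity as $\rho$ tends to the inclusion.*

*Proof.* Omit one generator of $\tilde A_1$ if that factor occurs. The remaining $d$ reflections $\mathrm{Id}-\alpha_i\otimes b_i$ have independent vectors $b_i$ and independent covectors $\alpha_i$. Their diagram is a forest, so after rescaling, the deformed Cartan matrix equals the original one. Complete the $b_i$ to a basis by a vector on which the $\alpha_i$ take fixed values. Comparing the deformed and original bases conjugates these $d$ reflections back to the original ones, by a map close to the identity. This proves the lemma, with $A=\mathrm{Id}$, except for $\tilde E_7\times\tilde A_1$.

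In that case, let $\nu$ be the null vector of the cusp, and let $(\alpha',b')$ define the retained generator of $\tilde A_1$. The omitted generator commutes with $\tilde E_7$. So it is defined by
$$b''=-b'+c\nu,\qquad\alpha''=-\alpha'+c'\langle\nu,\cdot\rangle,$$
with $c,c'$ close to the same nonzero number. Conjugate by the map that fixes $\ker\alpha'$ pointwise and multiplies $b'$ by $\sqrt{c/c'}$. This preserves the other generators and makes $c=c'$. The result is the original group with one wall moved slightly, parallel to itself. ∎

### 3.3. One-cusped manifold covers

**Proposition 3.4.** *Let $d=4$ and let $K\ge1$ be prime to 30. Then $\mathcal O$ has a manifold cover $M_K$ of degree $120K^3$ with exactly one cusp, whose cusp group is a sublattice of $KL$.*

*Proof.* Here $\Gamma=W\rtimes L$. Write the projection to $L$ as $\gamma\mapsto\sum k_i(\gamma)v_i$. Define $\pi_5,\pi_6:\Gamma\to\mathfrak S_5$ by
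$$\pi_5(\tau_{v_i})=(12345),\quad\pi_5(\sigma)=(13),\qquad\pi_6(\tau_{v_i})=(123)(45),\quad\pi_6(\sigma)=(14).$$
The images of $\sigma,\sigma_{v_i},\sigma_{v_{ij}},\sigma_{v_{123}}$ are
$$(13),(24),(35),(14)\quad\text{under }\pi_5,\qquad (14),(25),(34),(15)\quad\text{under }\pi_6 .$$
So the relations of Lemma 3.1 hold. Both lists generate $\mathfrak S_5$, so both maps are injective on the groups of type $A_4$ attached to the simplices of Lemma 3.2.

Every finite subgroup of $\Gamma$ is conjugate into one of these groups. Indeed, the centers of pairwise intersecting hemispheres differ by $0/1$-vectors up to sign, so they are vertices of one simplex.

Let $\mathrm{Aff}(\mathbb F_5)<\mathfrak S_5$ be the affine group, of order 20. Let $\chi:\mathrm{Aff}(\mathbb F_5)\to\mathbb Z/4$ be a surjection. Define $\Gamma_K<\Gamma$ by the conditions
$$\pi_5(\gamma)\text{ fixes }5,\qquad\pi_6(\gamma)\in\mathrm{Aff}(\mathbb F_5),\qquad\chi(\pi_6(\gamma))\equiv k_1(\gamma)\!\!\pmod4,\qquad K\mid k_i(\gamma)\ \text{ for all }i.$$
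Its index is at most $5\cdot6\cdot4\cdot K^3$.

If $\gamma\in\Gamma_K$ has finite order, then $k_1(\gamma)=0$. So $\pi_6(\gamma)\in\ker\chi$, and $\gamma$ has order 1 or 5. In the second case $\pi_5(\gamma)$ would be a 5-cycle, which the first condition excludes. Hence $\Gamma_K$ is torsion-free.

No nontrivial power of $(123)(45)$ is affine. So $L\cap\Gamma_K$ is defined by
$$30\mid k_1+k_2+k_3,\qquad 4\mid k_1,\qquad K\mid k_i.$$
It has index $120K^3$ in $L$. Therefore $\Gamma=\Gamma_KL$, which means that $M_K=\mathbb H^4/\Gamma_K$ has one cusp. ∎

Since $L$ preserves orientation and $\Gamma$ does not, $M_K$ is non-orientable.

## 4. A sufficient condition for Dehn fillings

For $s\in L\cap F$ nonzero, let $\mathcal O(s)$ be the filling of the cusp at $\infty$ along $s$. This cusp is replaced by the quotient of $(E/\mathbb Rs)\times\mathbb D^2$ by $\Pi/\mathbb Zs$, where the boundary of the product is identified with $E/\mathbb Zs$.

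**Definition 4.1.** An *$s$-system* consists of positive numbers $\theta,p_1,\dots,p_{d-1}$, linear forms $\phi,\ell_1,\dots,\ell_{d-1}$ on $E$, and a vector $m\in F$, such that
$$\phi(s)=2\pi,\qquad\ell_j(s)=0,\qquad\sum p_j=1,\qquad\sum p_j\ell_j=0.$$
We also require $\mathfrak S_N$ to fix $\phi$ and to permute the pairs $(p_j,\ell_j)$. Put
$$q=\frac{\phi^2+\sum p_j\ell_j^2}{\theta^2},\qquad H=\frac{\sum p_je^{\ell_j}-\cos\phi}{\theta^2},\qquad a=2\cos\phi-H+\partial_mH.$$
The *size* of the system is the maximum of $\theta$, $|\phi|$, the $|\ell_j|$, $|m|$ and $\|q-q_0\|$. The system is a *solution* if $a(\pm v_i)=0$ for all $i$ and
$$a(x)a(-x)=1\ \text{ for }x=v_{ij},v_{123}\quad(d=4),\qquad a(\varepsilon_1-\varepsilon_N)=1\quad(d\ge5).$$

**Proposition 4.2.** *There is $\epsilon_0>0$, independent of $s$, such that $\mathcal O(s)$ is properly convex of finite volume whenever some $s$-system of size less than $\epsilon_0$ is a solution. These fillings converge as the size tends to zero.*

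*Proof.* All limits below are taken as the size tends to zero. Convergence of functions is in $C^\infty$ on compact sets.

*Step 1: the cusp group.* Let $U=\mathbb R^{d-1}\oplus\mathbb C$ and write $e^{\ell}=(e^{\ell_j})_j$. Let $\tau_x$ act on $U$ by multiplication by $(e^{\ell(x)},e^{i\phi(x)})$, and let $\mathfrak S_N$ permute the real coordinates. Define $T:U\to V$ by
$$T(\xi,z)=\Big(\operatorname{Re}z,\ \ \theta^{-2}\big(\textstyle\sum p_j\xi_j\ell_j+(\operatorname{Im}z)\phi\big),\ \ 2\theta^{-2}\big(\sum p_j\xi_j-\operatorname{Re}z\big)\Big).$$
Then
$$\eta(x):=T(e^{\ell(x)},e^{i\phi(x)})=(\cos\phi(x),\nabla H(x),2H(x)).$$

We have $\sum p_j\ell_j=0$, and $\theta^{-2}(|\phi|^2+\sum p_j|\ell_j|^2)$ is bounded. So Taylor's formula gives $H\to q_0/2$, and $\eta(x)\to(1,x,|x|^2)$. No lower bound on the $p_j$ is needed here.

The vectors $(1,x,|x|^2)$ span $V$, so $T$ is invertible for small size. Transporting the action by $T$ gives $\rho:\Pi\to\mathrm{GL}(V)$ with $\rho(\pi)\eta(x)=\eta(\pi x)$. This representation tends to the inclusion, and $\rho(\tau_s)=\mathrm{Id}$.

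*Step 2: the reflection.* Put $\rho(\sigma)=\mathrm{Id}-\alpha_m\otimes b$. Since $b=\eta(0)$, we have
$$\alpha_m(\rho(\pi)b)=a(\pi(0))\qquad(\pi\in\Pi).$$
The reflection $\rho(\sigma)$ commutes with $\rho(\mathfrak S_N)$. The two Cartan entries between $\rho(\sigma)$ and its conjugate by $\rho(\tau_x)$ are $a(x)$ and $a(-x)$. For $d\ge5$, writing $\rho(r_0)=\mathrm{Id}-\alpha'\otimes b'$ gives
$$\alpha_m(b')\alpha'(b)=2-a(\varepsilon_1-\varepsilon_N)=1.$$
By Lemma 3.1, $\rho$ extends to $\Gamma$. It tends to the inclusion.

*Step 3: the tube.* Let $\beta(h)=\sqrt{(1+2\theta^2)h^{-2}+\theta^2}$ and define
$$\iota_s(x,h)=T\big(\beta(h)e^{\ell(x)},\,h^{-1}e^{i\phi(x)}\big)=h^{-1}\eta(x)+\frac{\beta(h)-h^{-1}}{\theta^2}\;\theta^2T(e^{\ell(x)},0).$$
This map is $\Pi$-equivariant. The fraction tends to $(h^2+2)/(2h)$, and $\theta^2T(e^\ell,0)\to(0,0,2)$. Hence $\iota_s\to\iota$.

As $q$ is positive definite, $(\ell,\phi)$ identifies $E/\mathbb Zs$ with $\{y\in\mathbb R^{d-1}:\sum p_jy_j=0\}\times\mathbb R/2\pi\mathbb Z$. Put $G(\xi)=\prod\xi_j^{p_j}$ and
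$$\mathcal T=\big\{(\xi,z):\ \xi_j>0,\ \ G(\xi)^2-(1+2\theta^2)|z|^2=\theta^2,\ \ |z|\le\tfrac13\big\}.$$
Then $T^{-1}\iota_s$ identifies $(E/\mathbb Zs)\times[3,\infty)$ with $\mathcal T\smallsetminus\{z=0\}$. Adding the locus $z=0$ is exactly the filling along $s$.

The hypersurface $\mathcal T$ is the level set $r=1$ of
$$r=\theta^{-1}\sqrt{G^2-(1+2\theta^2)|z|^2}.$$
As a function of $(G,z)$, this is increasing in $G$ and has negative semidefinite Hessian with radial kernel. The Hessian of $G$ in $\xi$ is also negative semidefinite with radial kernel. By the chain rule the same holds for $r$ on $U$. So $\mathcal T$ is convex in the sense of Section 2.2, including along $z=0$.

*Step 4: gluing.* Suppose first that $d\le7$. Fix a smooth function $\chi_1(h)\in[0,1]$ that vanishes for $h\le2$ and equals 1 for $h\ge3$. Fix a compactly supported smooth function $\chi_0\ge0$ on $\mathbb H^d$ such that
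$$\sum_{\gamma\in\Gamma}\chi_0\circ\gamma^{-1}+\sum_{\gamma\in\Gamma/\Pi}\chi_1\circ\gamma^{-1}=1.$$
Set
$$f=\sum_{\gamma\in\Gamma}\rho(\gamma)\circ(\chi_0\iota)\circ\gamma^{-1}+\sum_{\gamma\in\Gamma/\Pi}\rho(\gamma)\circ(\chi_1\iota_s)\circ\gamma^{-1}.$$
The map $f$ is $\rho$-equivariant, equals $\iota_s$ for $h\ge3$, and tends to $\iota$. The complement of the horoballs $\Gamma\{h>3\}$ is cocompact. So for small size, $f$ is a convex immersion everywhere. Together with $T|_{\mathcal T}$ it gives an atlas on the closed orbifold $\mathcal O(s)$, and Corollary 2.2 applies.

For $d=8,9$, add to the partition of unity a term for each additional cusp, and use the map $\iota_c$ of Lemma 3.3 there. The metric on those ends is that of a hyperbolic cusp, so it is complete and Corollary 2.2 again applies. Each end is the quotient of a horoball lying in a larger concentric horoball contained in the domain. The larger one is an ellipsoid, and the end has finite volume in its Hilbert metric. Busemann volume decreases when the domain grows, so $\mathcal O(s)$ has finite volume.

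*Step 5: convergence.* Dividing $\rho$ by $|\det\rho|^{1/(d+1)}$ gives holonomies in $\mathrm{SL}^\pm(V)$ that tend to the inclusion. The domain contains the projection of $f(\mathbb H^d)$, so every Hausdorff limit contains $\overline{\mathbb H^d}$.

For the reverse inclusion, recall that $r$ is positive, concave and homogeneous on the cone over the domain. So this cone lies in the half-space $\{dr_{f(p)}>0\}$ for each $p\in\mathbb H^d$. These half-spaces tend to the corresponding ones for $\iota$, whose closures intersect in the cone over $\overline{\mathbb H^d}$. ∎

## 5. The computation in dimension 4

Let $\mathcal L$ be the union of the seven lines spanned by the $v_i$, the $v_{ij}$ and $v_{123}$. This section proves the following.

**Proposition 5.1.** *For every $\epsilon>0$ there is $D>0$ such that each $s\in L$ with $\operatorname{dist}(s,\mathcal L)\ge D$ has a solution of size less than $\epsilon$.*

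From now on we write
$$u=s/|s|,\qquad t=2\pi/|s|,\qquad a^\pm(x)=\tfrac12\big(a(x)\pm a(-x)\big).$$
We treat $u$ and $t$ as continuous parameters.

### 5.1. Preparation of the computation

Let $(n,n',u)$ be a positive orthonormal basis of $E$, and let $\lambda\ne0$ and $\mu$ be real. The unknowns are a quadratic form $q$ near $q_0$ and a vector $m$ near 0.

Apply the Gram–Schmidt process, for the form dual to $q$, to the covectors $n,n',u$. We get forms $f_1,f_2,f_3$ with
$$q=f_1^2+f_2^2+f_3^2,\qquad f_1\in\mathbb R_{>0}\,n,\qquad f_1(u)=f_2(u)=0.$$
Put $\theta=t/f_3(u)$, $\phi=\theta f_3$ and $\vartheta=\theta^2(1+\theta^2/\lambda^2)$. Let $\mu_+>0>\mu_-$ be the roots of $z^2-\mu z-\vartheta$. We index the three pairs of the system by $1,+,-$ and set
$$\ell_1=\lambda f_1,\quad p_1=\frac{\theta^2}{\lambda^2+\theta^2},\qquad\ell_\pm=-\frac{\theta^2}\lambda f_1+\mu_\pm f_2,\quad p_\pm=\frac{(1-p_1)|\mu_\mp|}{\mu_+-\mu_-}.$$
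Then $\sum p_j=1$, $\sum p_j\ell_j=0$ and $\sum p_j\ell_j^2=\theta^2(f_1^2+f_2^2)$. So this is an $s$-system, and its quadratic form is $q$. We have
$$H=\frac{e^{\lambda f_1}-1}{\lambda^2+\theta^2}+\frac{\lambda^2}{\lambda^2+\theta^2}\cdot\frac{e^{-\theta^2f_1/\lambda}-1}{\theta^2}+e^{-\theta^2f_1/\lambda}J(f_2)+\frac{1-\cos\theta f_3}{\theta^2},$$
where $J''=\mu J'+\vartheta J+1$ and $J(0)=J'(0)=0$.

For fixed $\lambda\ne0$, therefore, $a$ is analytic in $t^2$ and in the other parameters, including at $t=0$. There
$$H=\frac{e^{\lambda f_1}-1-\lambda f_1}{\lambda^2}+\frac{e^{\mu f_2}-1-\mu f_2}{\mu^2}+\frac{f_3^2}2,\qquad a=2-H+\partial_mH.\tag{1}$$
These limits correspond to generalized cusps in the sense of [BCL], although we do not use that theory. Formula (1) is also analytic at $\lambda=0$.

Consider the nine equations
$$a^+(v_i)=a^-(v_i)=0,\qquad a^+(v_{ij})+\sqrt{1+a^-(v_{ij})^2}=0,\tag{2}$$
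and the defect
$$R=a^+(v_{123})+\sqrt{1+a^-(v_{123})^2}.$$
If (2) holds and $R=0$, then the system is a solution.

At $t=\lambda=\mu=0$ we have $a=2-q/2+q(m,\cdot)$, and $(q,m)=(q_0,0)$ solves (2). The Jacobian in $(q,m)$ is invertible. Indeed, a quadratic form is determined by its values at the $v_i$ and $v_{ij}$, and a linear form by its values at the $v_i$.

Hence, at $t=0$ and for small $\lambda,\mu$, the equations (2) have a unique solution near $(q_0,0)$. It depends analytically on $\lambda$, $\mu$ and the basis. Let $R_0$ be its defect.

Now fix a small $\lambda>0$. By compactness this solution extends to small $t$, uniformly over all bases and all $|\mu|\le\lambda$. Its defect satisfies
$$|R-R_0|\le C_\lambda t^2.\tag{3}$$

### 5.2. The defect at $t=0$

Let $X,Y,Z$ be the inner products of $n$ with $v_1,v_2,v_3$, and let $\Sigma_1,\Sigma_2,\Sigma_3$ be their elementary symmetric functions. Put
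$$c_{12}=XY(X+Y),\quad c_{13}=XZ(X+Z),\quad c_{23}=YZ(Y+Z),\quad c_{123}=(X+Y)(Y+Z)(Z+X).$$
Primes denote the same quantities for $n'$. Inverting the Gram matrix of the $v_i$ gives
$$\langle n,n'\rangle=\tfrac15(XX'+YY'+ZZ')+\tfrac1{10}\Sigma_1\Sigma_1',\qquad1=|n|^2=\tfrac1{10}(3\Sigma_1^2-4\Sigma_2).\tag{4}$$

**Lemma 5.2.** *Up to terms of order 4 in $(\lambda,\mu)$,*
$$R_0=\lambda^2Q(n)+\lambda\mu B(n,n')+\mu^2Q(n'),$$
*where*
$$Q=\tfrac1{20}\Sigma_3(2\Sigma_1^3+4\Sigma_1\Sigma_2-5\Sigma_3),\qquad B=\tfrac14\Big(c_{123}c_{123}'-\sum c_{ij}c_{ij}'\Big).$$

*Proof.* Changing the signs of $\lambda,\mu,m$ in (1) replaces $a(x)$ by $a(-x)$. By uniqueness, $q$ and $R_0$ are even in $(\lambda,\mu)$, and $m$ is odd.

To first order, $a^-$ is the sum of $-\frac16(\lambda f_1^3+\mu f_2^3)$ and a linear form, and it vanishes at the $v_i$. So for $I=ij$ or $I=123$, up to terms of order 3,
$$a^-(v_I)=-\tfrac12(\lambda c_I+\mu c_I').$$

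Consider the operator
$$\Delta g=g(v_{123})-\sum g(v_{ij})+\sum g(v_i)-g(0).$$
It kills polynomials of degree at most 2, and sends $\langle n,\cdot\rangle^4$ to $12\Sigma_1\Sigma_3$. Up to terms of order 4, (1) therefore gives
$$\Delta a^+=-\tfrac12(\lambda^2\Sigma_1\Sigma_3+\mu^2\Sigma_1'\Sigma_3').$$
To the same order, (2) and $a(0)=2$ give
$$R_0=\Delta a^++\tfrac12\Big(a^-(v_{123})^2-\sum a^-(v_{ij})^2\Big).$$
This yields $B$. Since $c_{123}^2-\sum c_{ij}^2=2\Sigma_1^3\Sigma_3-2\Sigma_3^2$, it also yields $Q=\frac14\Sigma_3(\Sigma_1^3-\Sigma_3-2\Sigma_1)$. By (4), this is the stated expression. ∎

Near the seven lines an expansion is not enough. We also need the following exact identities.

**Lemma 5.3.** *For $\mu=0$, the defect $R_0$ depends only on $\lambda$ and $n$. It is invariant under $n\mapsto-n$ and under permutations of $X,Y,Z$. It vanishes when $XYZ=0$.*

*Proof.* For $\mu=0$, formula (1) involves $f_2,f_3$ only through $f_2^2+f_3^2=q-f_1^2$. This gives the first claim. The invariances follow from the symmetries of (2) and uniqueness.

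Suppose $Z=0$. Then $a$ is a polynomial of degree at most 2 plus a multiple of $e^{\lambda f_1}$, and $f_1(v_3)=0$. Since $a(v_3)-a(0)=-2$, there is a linear form $\psi$ with
$$a(x+v_3)-a(x)=-2-\psi(x).$$
Taking $x=-v_3$ gives $\psi(v_3)=4$. For $i=1,2$, taking $x=v_i$ and $x=-v_{i3}$ gives
$$a(v_{i3})=a(-v_{i3})=-2-\psi(v_i).$$
By (2) this number is $-1$, so $\psi(v_i)=-1$. Now $x=v_{12}$ and $x=-v_{123}$ give $a(\pm v_{123})=a(\pm v_{12})$. Hence $R_0=0$. ∎

### 5.3. The change of sign

Let $\delta(u)=\operatorname{dist}(u,\mathcal L)$. For fixed $u$ and $\lambda>0$, the remaining parameters range over the connected cylinder
$$\mathcal C_u=\{(n,\mu):\ n\perp u,\ |n|=1,\ |\mu|\le\lambda\}.$$

**Lemma 5.4.** *For each sufficiently small $\lambda>0$ there is $c_\lambda>0$ with the following property. For every unit vector $u$, the function $R_0$ takes on $\mathcal C_u$ a value at least $c_\lambda\delta(u)^2$ and a value at most $-c_\lambda\delta(u)^2$.*

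*Proof.* For fixed $\lambda$, the second derivatives of $R_0$ are bounded uniformly in $u$. So it suffices to find a zero of $R_0$ with $\mu=0$ at which a partial derivative along $\mathcal C_u$ has absolute value at least $c\,\delta(u)$, with $c>0$ depending only on $\lambda$. We then move from that zero in both directions by a small fixed multiple of $\delta(u)$.

After permuting the $v_i$, assume that $u$ is proportional to $v_1+u_2v_2+u_3v_3$ with $|u_2|,|u_3|\le1$. The directions with $u_2,u_3\in\{0,1\}$ lie in $\mathcal L$. So for an absolute constant $C$,
$$\delta(u)\le C\max_{j=2,3}|u_j(1-u_j)|.\tag{5}$$

At $\mu=0$, regard $R_0$ as a function of $n$ on the unit sphere. It vanishes on the circle $Z=0$, so its differential there is $\Phi\,dZ$ for an analytic function $\Phi$ of $\lambda$ and $n$.

By Lemma 5.3, $\Phi$ vanishes where this circle crosses $X=0$ or $Y=0$. It also vanishes where $X+Y=0$. Indeed, $R_0$ is invariant under $(X,Y,Z)\mapsto(-Y,-X,-Z)$, which is the half-turn about those points. The zeros of $XY(X+Y)$ on the circle are simple, so this function divides $\Phi$ analytically. Lemma 5.2 then gives, uniformly on the circle,
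$$\Phi=\tfrac1{10}\lambda^2XY(X+Y)\big(X^2+4XY+Y^2+O(\lambda^2)\big).$$

Choose $n\perp u$ with $(X,Y,Z)$ proportional to $(u_2,-1,0)$. The factor of proportionality is bounded above and below. So is $|Z'|$, since $Z=Z'=0$ would force $u\parallel v_3$. The derivative of $R_0$ at $n$ along the unit circle of $u^\perp$ is $\pm\Phi Z'$. Its absolute value is thus comparable to
$$\lambda^2\,|u_2(1-u_2)|\;\big|u_2^2-4u_2+1+O(\lambda^2)\big|.\tag{6}$$
The point of $u^\perp$ with $Y=0$ gives the same estimate with $u_3$ in place of $u_2$.

The only root of $z^2-4z+1$ in $[-1,1]$ is $\zeta=2-\sqrt3$. By compactness it is enough to argue near each point $(u_2,u_3)$ of the square. Up to exchanging the indices 2 and 3, there are three cases.

1. *Neither $u_2$ nor $u_3$ equals $\zeta$.* The two estimates (6), together with (5), give the required bound nearby.

2. *$u_2=\zeta$ and $u_3\notin\{0,\zeta,1\}$.* The estimate (6) for $u_3$ is bounded below nearby.

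3. *$u_2=\zeta$ and $u_3\in\{0,\zeta,1\}$.* At the point $n$ chosen above we use $\partial_\mu R_0=\lambda B+O(\lambda^3)$. Since $Z=0$,
$$B=\tfrac14XY(X+Y)\,Z'(X'+Y')(X'+Y'+Z').$$
By (4), the conditions $n'\perp u$ and $n'\perp n$ read
$$X'+\zeta Y'+u_3Z'=0,\qquad2(\zeta X'-Y')=(1-\zeta)(X'+Y'+Z').$$
If $X'+Y'=0$, then $(X',Y',Z')$ is proportional to $(1,-1,2\sqrt3)$, and $u_3<0$. If $X'+Y'+Z'=0$, then it is proportional to $(1,\zeta,-1-\zeta)$, and $u_3=(1+\zeta^2)/(1+\zeta)$ lies strictly between $\zeta$ and 1. Both are excluded. So $B\ne0$, and $|\partial_\mu R_0|$ is bounded below nearby. ∎

*Proof of Proposition 5.1.* Fix $\lambda>0$ so small that Lemma 5.4 applies, and that the systems solving (2) have size less than $\epsilon$ for $|\mu|\le\lambda$ and all sufficiently small $t$.

If $\operatorname{dist}(s,\mathcal L)\ge D$, then $t\le2\pi\delta(u)/D\le 2\pi/D$. For large $D$, (3) therefore gives
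$$|R-R_0|<c_\lambda\delta(u)^2\quad\text{on }\mathcal C_u .$$
By Lemma 5.4, $R$ takes both signs on the connected set $\mathcal C_u$. So it vanishes somewhere. ∎

## 6. Higher dimensional examples

**Proposition 6.1.** *Let $5\le d\le9$. There is a nonempty open cone $\mathcal U\subset F$ such that every sufficiently long $s\in L\cap\mathcal U$ has a solution of size $O(1/|s|)$.*

*Proof.* The unknowns are $m\in F$ and an $\mathfrak S_N$-invariant quadratic form $q$ near $q_0$. Put
$$f=\frac{q(u,\cdot)}{\sqrt{q(u)}},\qquad\theta=\frac t{\sqrt{q(u)}},\qquad\phi=\theta f.$$
The spaces $F$ and $F^\perp$ are $q$-orthogonal. Write $q|_{F^\perp}=\sum\xi_j^2$, where $\xi_j=cx_j$ with $c>0$, and extend the $\xi_j$ by zero on $F$. In both cases below, $a$ is analytic in $t$ and equals $2-q/2+q(m,\cdot)$ at $t=0$.

*The case $d\ge7$.* Here $N=d-1$. Take $p_j=1/N$ and $\ell_j=\theta\sqrt N\,\xi_j$. The equations are
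$$a(\varepsilon_1-\varepsilon_N)=1,\qquad a^+(v_1)=a^-(v_1)=0,$$
and $(q,m)$ consists of three unknowns. At $t=0$ they have the solution $(q_0,0)$, with invertible Jacobian. The implicit function theorem gives the result.

*The case $d=5,6$.* Here $N=d-2$. Write $q=\sum\xi_j^2+g^2+f^2$, where $g$ vanishes on $u$ and on $F^\perp$. The sign of $g$ is fixed by an orientation of $F$. For a parameter $\kappa$ with $0<|\kappa|<1$, take
$$p_j=\frac{1-\kappa^2}N,\quad\ell_j=\theta\,\frac{\kappa g+\sqrt N\xi_j}{\sqrt{1-\kappa^2}}\quad(j\le N),\qquad p_{N+1}=\kappa^2,\quad\ell_{N+1}=-\theta\,\frac{\sqrt{1-\kappa^2}}\kappa\,g.$$
This is an $s$-system with quadratic form $q$. The pair $(q,m)$ now consists of six unknowns. The implicit function theorem solves the six equations
$$a(\varepsilon_1-\varepsilon_N)=1,\qquad a^+(v_i)=0\quad(i=1,2,3),\qquad a^-(v_1)=a^-(v_2)=0,$$
with $(q,m)=(q_0,0)+O(t)$, locally uniformly in $(\kappa,u)$.

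It remains to make $a^-(v_3)=\sum_ia^-(v_i)$ vanish. Since $\sum w_i=0$, we have $\sum q(m,v_i)=0$ and $\sum g(v_i)^3=3\prod g(v_i)$. So only the cubic term of $H$ contributes at first order, and
$$a^-(v_3)=-\frac{t\,\Psi(\kappa,u)}{6\kappa\sqrt{1-\kappa^2}}+O(t^2),$$
where
$$\Psi=\kappa\sqrt N\,S+3\kappa^2\sum_ig(w_i)|\omega_{j_i}|^2+3(2\kappa^2-1)\prod_ig(w_i).$$
Here $g$ is evaluated at $q=q_0$, and $S$ is the sum of the cubes of all coordinates of the three $\omega_{j_i}$. Thus $S=2/3$ for $d=5$, and $S=3/4$ for $d=6$.

At $u_0=w_1/|w_1|$ we have $\Psi(0,u_0)=0$ and $\partial_\kappa\Psi(0,u_0)>0$. Hence $\Psi(-\kappa_0,u)<0<\Psi(\kappa_0,u)$ for some small $\kappa_0>0$ and all $u$ near $u_0$.

Fix such a $u_1\ne u_0$. Then $\Psi(0,u_1)\ne0$. So $\Psi(\cdot,u_1)$ has opposite signs at the ends of a compact interval $I\subset(-1,1)$ not containing 0. For $u$ near $u_1$ and small $t>0$, the same holds for $a^-(v_3)$, which therefore vanishes at some $\kappa\in I$. ∎

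## 7. Proof of the main theorems

*Proof of Theorem A.* Apply Proposition 5.1 with the constant $\epsilon_0$ of Proposition 4.2, and let $D$ be the resulting number. The seven lines are rational, so the points of $L\smallsetminus\mathcal L$ are at distance at least some $\delta_0>0$ from $\mathcal L$. Choose $K$ prime to 30 with $K\delta_0\ge D$. Let $M$ be the manifold $M_K$ of Proposition 3.4 with its cusp truncated. Its boundary is the 3-torus $E/\Lambda$, with $\Lambda\subset KL$.

At most seven slopes of $\Lambda$ lie in $\mathcal L$. Every other slope $s$ has $\operatorname{dist}(s,\mathcal L)\ge D$. By Propositions 5.1 and 4.2, $\mathcal O(s)$ is properly convex. Since $M_K$ has only one cusp, the covering $M_K\to\mathcal O$ extends to an orbifold covering $M(s)\to\mathcal O(s)$. Hence the closed manifold $M(s)$ is properly convex.

Different values of $K$ give manifolds of different volumes. ∎

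*Proof of Theorem B.* For $d=4$, take the manifold above and a sequence of slopes whose distance from $\mathcal L$ tends to infinity. By Proposition 5.1 the sizes of the solutions can be taken to tend to zero, so the fillings converge.

For $d=5,6$, choose a torsion-free normal subgroup $\Gamma'<\Gamma$ of finite index such that $M=\mathbb H^d/\Gamma'$ has torus cusps. Such a subgroup exists by [MRS, Theorem 3.1]. The lattice $\Gamma'\cap L\cap F$ has rank 2, so it has infinitely many primitive vectors $s$ in the cone $\mathcal U$. These vectors are also primitive in $\Gamma'\cap L$.

The conjugates of $\tau_s$ give a slope on every cusp of $M$. The filling along these slopes is a closed manifold that covers $\mathcal O(s)$. Propositions 6.1 and 4.2 finish the proof. ∎

*Proof of Theorem C.* Apply Propositions 6.1 and 4.2 to the large multiples of a nonzero vector of $L\cap\mathcal U$. For $d=7$ the orbifold $\mathcal O$ has one cusp by Lemma 3.2, so the fillings are closed. ∎
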